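\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}

\newtheorem{lm}{Lemma}[section]
\newtheorem{prop}[lm]{Proposition}
\newtheorem{corollary}[lm]{Corollary}
\newtheorem{theorem}[lm]{Theorem}
\theoremstyle{definition}
\newtheorem{defn}[lm]{Definition}
\newtheorem{ex}[lm]{Example}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\VV}{\mathbb{V}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\CM}{\operatorname{CM}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\len}{\operatorname{len}}
\newcommand{\ov}{\overline}

\title{Classification of Rigid Indecomposable Modules\\ in Grassmannian Cluster Categories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
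\maketitle

\begin{abstract}
The rank $1$ modules in the Grassmannian cluster category $\CM(B_{k,n})$ are indexed by $k$-subsets, and two of them have no extensions exactly when the subsets are weakly separated. We extend both statements to rigid modules of every rank, for all $k$ and $n$. The rigid indecomposable modules of rank $d$ are in bijection with the necklaces of $d$ subsets which are $(d^2-1)$-interlacing with themselves and whose diagram has a ruling. We construct each module explicitly from its necklace. Two different such modules, of ranks $d$ and $d'$, have no extensions exactly when their necklaces are $dd'$-interlacing. This gives a compatibility rule for all cluster variables of the Grassmannian. We also obtain a classification of the rigid modules over all preprojective algebras of type $A$.
\end{abstract}

\section{Introduction}

The cluster variables of $\CC[\Gr(2,n)]$ are the diagonals and sides of a polygon, and two of them are compatible when they do not cross \cite{FZ}. In Scott's cluster structure on $\CC[\Gr(k,n)]$ \cite{Scott}, the Pl\"ucker coordinates behave in a similar way, with the weak separation of \cite{LZ} in place of non-crossing. In general, however, there are infinitely many further cluster variables, of arbitrarily large degree.

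Building on the work of Geiss, Leclerc and Schr\"oer on preprojective algebras \cite{GLS08}, Jensen, King and Su \cite{JKS} categorified this cluster structure by the category $\CM(B_{k,n})$ of Cohen-Macaulay modules over an order $B_{k,n}$. A cluster variable of degree $d$ corresponds to an indecomposable module $M$ of rank $d$ which is \emph{rigid}, that is, $\Ext^1(M,M)=0$. Classifying these modules is a basic problem of the subject \cite{BBGEL}. They are described in \cite{JKS} in rank $1$ and in the finite types, and the tame cases $(3,9)$ and $(4,8)$ are studied in \cite{BBGE,BBGEL,BFL}. In rank $2$, Baur, Bogdanic and Li \cite{BBL} constructed indecomposable modules explicitly and showed that their rank $1$ layers usually do not determine them. A family of rigid rank $2$ modules, conjectured to be complete, appears in \cite{BBGEL,LY}. For preprojective algebras of type $A$, Lapid and M\'inguez \cite{LM} characterised rigidity combinatorially for regular multisegments, and Lapid \cite{Lap} gave an algorithm deciding it for multiplicity-free ones.

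In this paper we classify the rigid indecomposable modules of all ranks, for all $k$ and $n$. A \emph{necklace} of rank $d$ is a cyclic sequence $(A_1,\dots,A_d)$ of subsets of $\{1,\dots,n\}$, of total size $kd$, which is not a repetition of a shorter sequence. Writing the indicator functions of the $A_a$ one after another gives a cyclic binary word $w$ of length $dn$. We use two combinatorial notions.
\begin{itemize}
\item The \emph{interlacing number} $\iota(w,w')$ is half the number of sign changes in the differences $w-w'$, counted over all ways of aligning the two words modulo $n$ (Definition~\ref{def:iota}). For two $k$-subsets it is the number $r$ for which they are $r$-interlacing in the sense of \cite{BBL}.
\item The word $w$ traces a closed curve winding $d$ times around a cylinder. A \emph{ruling} is a way of cutting this curve at some of its crossings into $d$ curves winding once, subject to an order condition at each cut (Definition~\ref{def:ruling}).
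\end{itemize}
We call a necklace $w$ of rank $d$ \emph{rigid} if $\iota(w,w)=d^2-1$ and $w$ has a ruling.

\begin{theorem}[Theorem~\ref{thm:main}, Theorem~\ref{thm:construction}]
There is a bijection $w\mapsto M(w)$ from the rigid necklaces of rank $d$ to the isomorphism classes of rigid indecomposable modules of rank $d$ in $\CM(B_{k,n})$. A rigid necklace has exactly one ruling. This ruling gives an explicit construction of $M(w)$ from $d$ modules of rank $1$.
\end{theorem}

Whether a necklace is rigid can be checked in time polynomial in $n$ and $d$ (Proposition~\ref{prop:test}). The second result is the form that weak separation takes in higher rank.

\begin{theorem}[Theorem~\ref{thm:ext}, Corollary~\ref{cor:cluster}]
Let $w\ne w'$ be rigid necklaces of ranks $d$ and $d'$. Then $\Ext^1(M(w),M(w'))$ is a direct sum of exactly $\iota(w,w')-dd'$ non-zero cyclic modules over the centre of $B_{k,n}$. In particular, two different cluster variables of $\CC[\Gr(k,n)]$, of degrees $d$ and $d'$, are compatible if and only if their necklaces have interlacing number $dd'$.
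\end{theorem}

For $d=d'=1$, the first statement is due to Baur and Bogdanic \cite{BB}. Since a module is rigid exactly when there are no extensions between its indecomposable summands, the two theorems describe all rigid modules. They also cover the preprojective algebras of type $A$.

\begin{theorem}[Theorem~\ref{thm:preproj}]
Let $m\ge2$. The rigid indecomposable modules over the preprojective algebra of type $A_m$ are in bijection with the rigid necklaces $(A_1,\dots,A_d)$ for $(k,n)=(m,2m)$ in which every $A_a\cap[m+2,2m]$ is a possibly empty final segment of $[m+2,2m]$, with $m$ explicit necklaces of rank $1$ left out. Extensions vanish by the same rule as above, and the multisegment of a module can be read from its ruling.
\end{theorem}

The method is to reduce modulo the central element $t$. The module $M/tM$ is a direct sum of band modules over a string algebra, so it is described by cyclic words. We show that it detects rigidity and determines a rigid module. We then decide which words occur by passing to closed sequences of flags.

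Several ideas are borrowed. Reduction modulo $t$ imitates the restriction of exceptional bundles on a del Pezzo surface to an anticanonical curve \cite{KO}. The flags are analogues of the canonical filtration of the $p$-kernel of a $p$-divisible group \cite{Oort}. Rulings are Deodhar's distinguished subexpressions \cite{Deo}; the name comes from Legendrian knot theory \cite{CP}. The main external input is the description of band modules and their homomorphisms \cite{GP,BR,Kr}. We do not prove the conjecture that every rigid indecomposable module comes from a cluster variable.

Section~\ref{sec:prelim} describes modules as chains of lattices. In Section~\ref{sec:necklaces} we attach a necklace to a rigid module and compute extensions. Section~\ref{sec:rulings} introduces rulings. Section~\ref{sec:class} contains the classification, the construction and examples. The last section treats preprojective algebras.

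\section{Preliminaries}\label{sec:prelim}

We use the setting of \cite[Section 3]{JKS}. Fix $0<k<n$. The quiver $\Gamma_n$ has vertex set $\ZZ/n$ and arrows $x_i\colon i-1\to i$ and $y_i\colon i\to i-1$. The algebra $B=B_{k,n}$ is its completed path algebra over $\CC$ modulo the relations $xy=yx$ and $x^k=y^{n-k}$. Its centre is $Z=\CC[[t]]$, where $t$ acts as $xy$ at each vertex. Put $K=\CC((t))$.

The category $\CM(B)$ consists of the finitely generated $B$-modules that are free over $Z$. It is a Krull-Schmidt category. The \emph{rank} of $M$ is the $Z$-rank of $M$ at any one vertex. The algebra $B\otimes_ZK$ is a matrix algebra over $K$. Hence, if $M$ and $M'$ have ranks $d$ and $d'$, then $\Hom(M,M')$ is free of rank $dd'$ over $Z$, and $\Ext^1(M,M')$ has finite length. Write $\mu(M,M')$ for the number of summands when $\Ext^1(M,M')$ is written as a direct sum of non-zero cyclic $Z$-modules.

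The arrows become invertible over $K$, and $y^n=t^k$. We use the arrows $y_i$ to identify the spaces at the different vertices. A module of rank $d$ is then a chain of $Z$-lattices $M_i$, $i\in\ZZ$, in a $d$-dimensional $K$-space $\VV$, with
\begin{equation}\label{eq:chain}
tM_{i-1}\subset M_i\subset M_{i-1},\qquad M_{i+n}=t^kM_i .
\end{equation}
Here $y_i$ is the inclusion, $x_i$ is multiplication by $t$, and $M_i$ is identified with $M_{i+n}$ through $t^k$. Homomorphisms are the $K$-linear maps that take each $M_i$ into $M'_i$. The rank $1$ module $L_I$ of a $k$-subset $I$ has the lattices $t^{|I\cap[1,i]|}Z$ for $0\le i\le n$.

We write $\ov M=M/tM$. This is a finite-dimensional representation of $\Gamma_n$ on which $xy=yx=0$ and on which $x$ and $y$ are nilpotent.

\begin{lm}\label{lm:modt}
For $M,M'\in\CM(B)$ of ranks $d,d'$ we have
\[
\dim\Hom(\ov M,\ov{M'})=dd'+\mu(M,M').
\]
If $\mu(M,M')=0$, then every homomorphism $\ov M\to\ov{M'}$ lifts to a homomorphism $M\to M'$.
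\end{lm}

\begin{proof}
Apply $\Hom(M,-)$ to $0\to M'\xrightarrow{t}M'\to\ov{M'}\to0$. This gives an exact sequence
\[
0\to\Hom(M,M')/t\Hom(M,M')\to\Hom(\ov M,\ov{M'})\to\{\xi\in\Ext^1(M,M'):t\xi=0\}\to0 .
\]
The outer terms have dimensions $dd'$ and $\mu(M,M')$.
\end{proof}

We call $M$ \emph{graded} if $\VV=V\otimes_\CC K$ and $M_i=\prod_jF_i^jt^j$ for increasing filtrations $(F_i^j)_{j\in\ZZ}$ of the vector space $V$. In this case $\ov M_i=\bigoplus_jF_i^j/F_i^{j-1}$. The map $y$ has degree $0$, the map $x$ has degree $1$, and the identification of $\ov M_i$ with $\ov M_{i+n}$ has degree $k$. Gradings of other representations of $\Gamma_n$ will follow the same convention. The next lemma is standard, see \cite[Section 6]{JKS}.

\begin{lm}\label{lm:graded}
\textup{(a)} Every rigid module is isomorphic to a graded module.

\textup{(b)} Let $\phi\colon N\to N'$ be an isomorphism of indecomposable finite-dimensional representations, and assume that $N$ and $N'$ are graded. Then some homogeneous component of $\phi$ is an isomorphism.
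\end{lm}

\begin{proof}
(a) Let $f\in K$ act on $\VV\oplus\VV$ by $f\cdot(v,v')=(fv,\,fv'+t\frac{df}{dt}v)$. The lattices $M_i\oplus M_i$ satisfy \eqref{eq:chain} and form an extension of $M$ by $M$. A splitting has the form $v\mapsto(v,\nabla v)$, where $\nabla$ preserves every $M_i$ and $\nabla(fv)=f\nabla v+t\frac{df}{dt}v$.

The eigenvalues of $\nabla$ on $t^rM_i/t^{r+1}M_i$ are those on $M_i/tM_i$ increased by $r$. So each eigenvalue occurs for finitely many $r$. Decompose the spaces $M_i/t^rM_i$ into generalised eigenspaces and pass to the limit. We find that $M_i$ is the product of its intersections with the generalised eigenspaces $\VV^c$ of $\nabla$. Since $t\VV^c=\VV^{c+1}$, we can take $V=\bigoplus\VV^c$, where $c$ runs over representatives of $\CC/\ZZ$.

(b) The components $\phi_j$ are homomorphisms, and $\sum_j\phi^{-1}\phi_j=1$ in the local ring $\End(N)$. So one of the summands is invertible.
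\end{proof}

\section{Necklaces and interlacing}\label{sec:necklaces}

In this section we attach a necklace to every rigid indecomposable module and show that it determines the module.

\begin{defn}
A \emph{word of rank $d$} is a non-constant function $w\colon\ZZ\to\{0,1\}$ such that $dn$ is the smallest positive multiple of $n$ which is a period of $w$. Two words are \emph{equivalent} if they differ by a shift by a multiple of $n$. A \emph{necklace} of rank $d$ is an equivalence class of words of rank $d$ with exactly $kd$ ones in each period of length $dn$.
\end{defn}

We denote a necklace by any of its words, or by $(A_1,\dots,A_d)$, where $A_a=\{1\le i\le n:w((a-1)n+i)=1\}$. The necklaces of rank $1$ are the $k$-subsets.

\begin{defn}\label{def:iota}
Let $w,w'$ be words of ranks $d,d'$. The \emph{interlacing number} $\iota(w,w')$ is the number of pairs $(p,p')\in\ZZ/dn\times\ZZ/d'n$, with $p\equiv p'\pmod n$, such that
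\begin{enumerate}
\item[(i)] $w(p)=0$ and $w'(p')=1$;
\item[(ii)] for the smallest $s>0$ with $w(p+s)\ne w'(p'+s)$, we have $w(p+s)=1$ and $w'(p'+s)=0$.
\end{enumerate}
We say that $w$ and $w'$ are \emph{$r$-interlacing} if $\iota(w,w')=r$.
\end{defn}

The pairs $(p,p')$ fall into cycles under $(p,p')\mapsto(p+1,p'+1)$. On each cycle we count the changes of $w(p)-w'(p')$ from negative to positive, ignoring zeros. There are equally many changes in the other direction, so $\iota$ is symmetric. Two different $k$-subsets are weakly separated exactly when they are $1$-interlacing.

Let $w$ be a word of rank $d$ and let $\lambda\in\CC^*$. The \emph{band module} $N(w,\lambda)$ is spanned by vectors $b_p$ at the vertices $p\bmod n$, for $p\in\ZZ$, subject to $b_{p+dn}=\lambda b_p$. The arrows act by
\begin{equation}\label{eq:band}
\begin{aligned}
xb_{p-1}&=b_p,& yb_p&=0 &&\text{if }w(p)=1,\\
xb_{p-1}&=0,& yb_p&=b_{p-1}&&\text{if }w(p)=0.
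\end{aligned}
\end{equation}
Replacing each $b_p$ by a copy of $\CC^m$, and $\lambda$ by a Jordan block with eigenvalue $\lambda$, gives the band module $N(w,\lambda,m)$. The same rule on a finite interval of indices $p$ gives a \emph{string module}. We use the following known facts.

\begin{theorem}[\cite{GP,BR,Kr}]\label{thm:bands}
The indecomposable finite-dimensional representations of $\Gamma_n$ with $xy=yx=0$ and with $x,y$ nilpotent are the string modules and the band modules. Moreover,
\[
\dim\Hom\bigl(N(w,\lambda,m),N(w',\lambda',m')\bigr)=mm'\,\iota(w,w')+\delta,
\]
where $\delta=\min(m,m')$ if $w$ and $w'$ are equivalent and $\lambda=\lambda'$, and $\delta=0$ otherwise.
\end{theorem}

In \cite{Kr}, the first term is a count of finite strings which occur as a factor of the first band and as a substring closed under the arrows in the second. These are the pairs in Definition~\ref{def:iota}. Indeed, the interval $b_p,\dots,b_{p+s-1}$ is a factor when $w(p)=0$ and $w(p+s)=1$, and it is closed under the arrows when $w(p)=1$ and $w(p+s)=0$.

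\begin{prop}\label{prop:sumofbands}
If $M\in\CM(B)$ has rank $d$, then $\ov M$ is a direct sum of band modules, and the ranks of the maps $x_1,\dots,x_n$ on $\ov M$ add up to $kd$.
\end{prop}

\begin{proof}
On $\ov M$, the image of $x_i$ is $tM_{i-1}/tM_i$ and the image of $y_i$ is $M_i/tM_{i-1}$. Their dimensions add up to $d$. Hence the ranks of all $2n$ arrows add up to $dn=\dim\ov M$. For a band module this sum equals the dimension, while for a string module it is one less. So no string module occurs. Finally, the ranks of the $x_i$ add up to $\dim M_0/M_n=kd$.
\end{proof}

Lemma~\ref{lm:modt}, Theorem~\ref{thm:bands} and Proposition~\ref{prop:sumofbands} compute $\mu(M,M')$ from the bands of $\ov M$ and $\ov{M'}$, for arbitrary modules $M$ and $M'$. For rigid modules the answer is as follows.

\begin{theorem}\label{thm:ext}
\textup{(a)} A module $M\in\CM(B)$ of rank $d$ is rigid and indecomposable if and only if $\ov M\cong N(w,\lambda)$ for some $\lambda\in\CC^*$ and some necklace $w$ of rank $d$ with $\iota(w,w)=d^2-1$. We call $w$ \emph{the necklace of $M$}.

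\textup{(b)} Let $M$ and $M'$ be rigid indecomposable modules of ranks $d$ and $d'$, with necklaces $w$ and $w'$. If $w=w'$, then $M\cong M'$. If $w\ne w'$, then
\[
\mu(M,M')=\iota(w,w')-dd' .
\]
\end{theorem}

\begin{proof}
(a) Let $M$ be rigid and indecomposable. By Lemma~\ref{lm:modt}, $\End(\ov M)$ has dimension $d^2$ and is a quotient of the local ring $\End(M)$. So $\ov M$ is indecomposable, say $\ov M\cong N(w,\lambda,m)$ with $w$ of rank $d_0$. Then $d=md_0$, and Theorem~\ref{thm:bands} gives
\[
m^2d_0^2=m^2\iota(w,w)+m .
\]
Thus $m^2$ divides $m$. It follows that $m=1$, $d_0=d$ and $\iota(w,w)=d^2-1$. By Proposition~\ref{prop:sumofbands}, $w$ has $kd$ ones in a period.

Conversely, if $\ov M\cong N(w,\lambda)$ and $\iota(w,w)=d^2-1$, then $\dim\End(\ov M)=d^2$, so $\mu(M,M)=0$. The module $M$ is indecomposable because $\ov M$ is.

(b) For $w\ne w'$ the formula follows from Lemma~\ref{lm:modt} and Theorem~\ref{thm:bands}. Let $w=w'$, with $\ov M\cong N(w,\lambda)$ and $\ov{M'}\cong N(w,\lambda')$. Then $d^2+\mu(M,M')=d^2-1+\delta$, where $\delta=1$ if $\lambda=\lambda'$ and $\delta=0$ otherwise. This forces $\lambda=\lambda'$ and $\mu(M,M')=0$. So there is an isomorphism $\ov M\to\ov{M'}$, and it lifts to a map $M\to M'$. The lift is surjective by Nakayama's lemma, and it is injective since the ranks agree.
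\end{proof}

Each cluster variable of degree $d$ corresponds to a rigid indecomposable module of rank $d$ \cite[Section 9]{JKS}, and so has a necklace. Two cluster variables are \emph{compatible} if they lie in a common cluster. This happens if and only if $\Ext^1$ between their modules vanishes. Indeed, the dimension of this space is an entry of an $f$-vector \cite{FK}, and that entry is zero exactly for compatible variables \cite{FG}.

\begin{corollary}\label{cor:cluster}
A cluster variable of $\CC[\Gr(k,n)]$ is determined by its necklace. Two different cluster variables of degrees $d$ and $d'$ are compatible if and only if their necklaces are $dd'$-interlacing. \qed
\end{corollary}

\section{Rulings}\label{sec:rulings}

It remains to find the necklaces that occur. In this section $w$ is any necklace of rank $d$, represented by a fixed word.

\subsection{The diagram of a necklace}

Define $h\colon\ZZ\to\ZZ$ by $h(0)=0$ and $h(p)-h(p-1)=w(p)$. We call the elements $a\in\ZZ/d$ \emph{strands}. The \emph{letter} and the \emph{depth} of the strand $a$ in column $i\in\ZZ$ are
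\[
w_a(i)=w(i+an),\qquad h_a(i)=h(i+an)-ak .
\]
The depth is well defined because $h(p+dn)=h(p)+kd$. We have $h_a(i)-h_a(i-1)=w_a(i)$ and $h_a(i+n)=h_{a+1}(i)+k$.

For $a\ne b$, the function $h_a-h_b$ is periodic and not identically zero. We write $a<_ib$ if $h_a(i')<h_b(i')$ for the largest $i'\le i$ at which the two depths differ. This is a total order on the strands. It is obtained by sorting the strands by their depth in column $i$ and breaking ties by $<_{i-1}$. In particular, a pair $a<_{i-1}b$ changes its order in column $i$ exactly when
\begin{equation}\label{eq:cross}
h_a(i-1)=h_b(i-1),\qquad w_a(i)=1,\qquad w_b(i)=0 .
\end{equation}

The \emph{diagram} of $w$ has the columns $0,\dots,n$. In column $i$ the strands occupy the positions $1,\dots,d$ from top to bottom, in the order $<_i$. Between columns $i-1$ and $i$, the pairs \eqref{eq:cross} cross once and no other pairs cross. We draw the crossings one after another, so that each one exchanges two adjacent positions. Let $\ell$ be the total number of crossings. The position of the strand $a$ in column $n$ is that of the strand $a+1$ in column $0$. So gluing these two columns gives a single closed curve.

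\begin{defn}\label{def:ruling}
Let $S$ be a set of crossings of the diagram, called \emph{switches}. Replace each switch by two arcs that touch without crossing. The diagram then consists of $d$ \emph{wires} running from column $0$ to column $n$. Number the wires by their positions in column $0$. We call $S$ a \emph{ruling} of $w$ if
\begin{enumerate}
\item[(R1)] for each $r$, the wire $r$ ends in position $r$;
\item[(R2)] at each switch, the upper wire has the larger number.
\end{enumerate}
\end{defn}

\subsection{Galleries of flags}

Let $V$ be a vector space of dimension $d$. An ordered basis of $V$ gives a complete flag, whose members are spanned by the initial segments of the basis.

\begin{defn}
A \emph{gallery} of type $w$ is a sequence $\G=(\G_i)_{i\in\ZZ}$ of complete flags in $V$, with $\G_{i+n}=\G_i$, which has the following property. For each $i$ there is a basis $(u_a)_{a\in\ZZ/d}$ of $V$ that gives $\G_{i-1}$ in the order $<_{i-1}$ and gives $\G_i$ in the order $<_i$. We say that such a basis is \emph{adapted to step $i$}.
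\end{defn}

Given a gallery, let $F_i^j$ be the member of $\G_i$ of dimension $|\{a:h_a(i)\le j\}|$, and put $M_i=\prod_jF_i^jt^j$. For a basis adapted to step $i$ we have
\begin{equation}\label{eq:adapted}
M_{i-1}=\bigoplus_aZ\,t^{h_a(i-1)}u_a,\qquad M_i=\bigoplus_aZ\,t^{h_a(i)}u_a .
\end{equation}
Also $F_{i+n}^{j+k}=F_i^j$. Thus \eqref{eq:chain} holds, and we obtain a graded module $M(\G)\in\CM(B)$.

\begin{prop}\label{prop:gallery-band}
If $\G$ is a gallery of type $w$, then $\ov{M(\G)}\cong N(w,\lambda)$ for some $\lambda\in\CC^*$. Moreover, the filtrations $F_i^\bullet$ determine the flags $\G_i$.
\end{prop}

\begin{proof}
Let $N$ be a finite-dimensional representation of $\Gamma_n$. For a subspace $U\subset N_{i-1}$, define the subspaces $\theta_1U=x_i(U)$ and $\theta_0U=y_i^{-1}(U)$ of $N_i$. For a binary sequence $\epsilon=(\epsilon_1,\dots,\epsilon_s)$, put $\theta_\epsilon=\theta_{\epsilon_s}\cdots\theta_{\epsilon_1}$ and
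\[
\nu_i^\epsilon(N)=\dim\theta_\epsilon(N_{i-s})-\dim\theta_\epsilon(0).
\]
This is an isomorphism invariant, and it is additive on direct sums. We compute it for $N=\ov M$, where $M=M(\G)$.

Call a set $S$ of strands \emph{$i$-initial} if the conditions $b\in S$, $a<_ib$ and $h_a(i)=h_b(i)$ imply $a\in S$. For such a set, let $\langle S\rangle_i\subset\ov M_i$ be the span of the classes of the vectors $t^{h_a(i)}u_a$, $a\in S$, where $(u_a)$ is a basis giving $\G_i$ in the order $<_i$. The degree $j$ part of $\langle S\rangle_i$ is the image of a member of $\G_i$ in $F_i^j/F_i^{j-1}$. So $\langle S\rangle_i$ does not depend on the basis.

Let $S$ be $(i-1)$-initial and let $C=\{a:w_a(i)=1\}$. Suppose that $a<_ib$ and $h_a(i)=h_b(i)$. There are two possibilities:
\begin{itemize}
\item $a\in C$ and $b\notin C$;
\item $w_a(i)=w_b(i)$, $h_a(i-1)=h_b(i-1)$ and $a<_{i-1}b$.
\end{itemize}
It follows that $S\cap C$ and $S\cup C$ are $i$-initial. Using \eqref{eq:adapted}, we get
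\begin{equation}\label{eq:theta}
\theta_1\langle S\rangle_{i-1}=\langle S\cap C\rangle_i,\qquad \theta_0\langle S\rangle_{i-1}=\langle S\cup C\rangle_i .
\end{equation}
By induction, $\theta_\epsilon(\ov M_{i-s})=\langle S^+\rangle_i$ and $\theta_\epsilon(0)=\langle S^-\rangle_i$ for $i$-initial sets $S^-\subset S^+$. Their difference is the set of strands $a$ with $(w_a(i-s+1),\dots,w_a(i))=\epsilon$. Hence $\nu_i^\epsilon(\ov M)$ counts the occurrences of $\epsilon$ in a period of $w$ that end at an index congruent to $i$ modulo $n$.

In a band module $N(w',\lambda',m')$, the rule \eqref{eq:theta} holds for all sets of indices, by \eqref{eq:band}. So there $\nu_i^\epsilon$ is $m'$ times the corresponding count for $w'$. By Proposition~\ref{prop:sumofbands}, $\ov M$ has such a band module as a summand. Then every finite piece of $w'$ occurs in $w$ at the same place modulo $n$. Since both words are periodic, they are equivalent. Comparing dimensions gives $\ov M\cong N(w,\lambda')$.

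For the last statement, fix a strand $a$ and let $\epsilon$ consist of its $dn$ letters ending in column $i$. Then $S^+\setminus S^-=\{a\}$. As both sets are $i$-initial, the strands of depth $h_a(i)$ in $S^+$ are $a$ and those preceding it. So the member of $\G_i$ ending with $a$ is the preimage in $F_i^{h_a(i)}$ of the degree $h_a(i)$ part of $\theta_\epsilon(\ov M_{i-dn})$. This depends only on the filtrations.
\end{proof}

\begin{prop}\label{prop:band-gallery}
If $M$ is a graded module with $\ov M\cong N(w,\lambda)$, then $M\cong M(\G)$ for a gallery $\G$ of type $w$.
\end{prop}

\begin{proof}
Grade $N(w,\lambda)$ by giving $b_{i+an}$ the degree $h_a(i)$ in column $i$. By Lemma~\ref{lm:graded}(b), there is a homogeneous isomorphism $N(w,\lambda)\to\ov M$. After multiplying all lattices by a power of $t$, it has degree $0$. We may therefore regard $b_{i+an}$ as an element of $F_i^{j}/F_i^{j-1}$, where $j=h_a(i)$.

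Lift these elements to $V$ and list them in the order $<_i$. This gives a complete flag $\G_i$ refining $F_i^\bullet$. The flag does not depend on the lifts, and $\G_{i+n}=\G_i$.

To find a basis adapted to step $i$, let $u_a$ be a lift of $b_{i-1+an}$ if $w_a(i)=1$, and a lift of $b_{i+an}$ if $w_a(i)=0$. The maps $x$ and $y$ on $\ov M$ are induced by the identity of $V$. So \eqref{eq:band} shows that in both cases $u_a$ lifts $b_{i-1+an}$ as well as $b_{i+an}$. Hence $\G$ is a gallery, and $M=M(\G)$.
\end{proof}

Now let $V=\CC^d$, with standard basis $e_1,\dots,e_d$. Let $X(w)$ be the variety of galleries of type $w$ for which $\G_0$ is the standard flag. We write $[Y]$ for the Hodge-Euler polynomial of a variety $Y$, and put $q=[\CC]$. This invariant is additive on locally closed decompositions and multiplicative on Zariski locally trivial bundles. The next lemma is Deodhar's decomposition \cite{Deo} in our setting.

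\begin{lm}\label{lm:deodhar}
A gallery of type $w$ exists if and only if $w$ has a ruling. More precisely,
\[
[X(w)]=\sum_{S\ \mathrm{ruling}}(q-1)^{|S|}q^{(\ell-|S|)/2}.
\]
\end{lm}

\begin{proof}
Between two columns, any two strands cross at most once, so the crossings form a reduced word. By the Bruhat decomposition, a point of $X(w)$ is therefore the same as a sequence of $\ell+1$ flags, beginning and ending with the standard flag, with the following property: the two flags on either side of a crossing of the positions $c$ and $c+1$ differ exactly in their $c$-dimensional members.

Each flag lies in the orbit, under the upper triangular group, of a unique coordinate flag $(e_{r_1},\dots,e_{r_d})$. Label the position $c$ by $r_c$. Given the flag before a crossing, the possible flags after it form an affine line. If $r_c<r_{c+1}$, all of them have these two labels exchanged. If $r_c>r_{c+1}$, exactly one of them has the labels exchanged, and the others keep the labels.

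So the possible sequences of labels are the rulings, the switches being the crossings at which the labels are kept. Among the other $\ell-|S|$ crossings, half raise the number of inversions and half lower it. Thus the part of $X(w)$ belonging to $S$ is built from $|S|$ bundles with fibre $\CC^*$ and $(\ell-|S|)/2$ bundles with fibre $\CC$.
\end{proof}

In particular, the existence of a ruling does not depend on the word chosen for $w$, or on the order in which the crossings are drawn.

\section{Classification and construction}\label{sec:class}

Recall that a necklace $w$ of rank $d$ is \emph{rigid} if $\iota(w,w)=d^2-1$ and $w$ has a ruling.

\begin{theorem}\label{thm:main}
Sending a module to its necklace is a bijection from the isomorphism classes of rigid indecomposable modules of rank $d$ in $\CM(B_{k,n})$ to the rigid necklaces of rank $d$.
\end{theorem}

\begin{proof}
Let $M$ be rigid and indecomposable, with necklace $w$. Then $\iota(w,w)=d^2-1$ by Theorem~\ref{thm:ext}(a). By Lemma~\ref{lm:graded}(a) we may assume that $M$ is graded. Proposition~\ref{prop:band-gallery} gives a gallery of type $w$, so $w$ has a ruling by Lemma~\ref{lm:deodhar}. Thus $w$ is rigid. The map is injective by Theorem~\ref{thm:ext}(b).

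Conversely, let $w$ be a rigid necklace. By Lemma~\ref{lm:deodhar} there is a gallery $\G$ of type $w$, and $\ov{M(\G)}\cong N(w,\lambda)$ by Proposition~\ref{prop:gallery-band}. Theorem~\ref{thm:ext}(a) shows that $M(\G)$ is rigid and indecomposable, with necklace $w$.
\end{proof}

We denote the module of a rigid necklace $w$ by $M(w)$. It can be written down from a ruling as follows.

Let $\eta_c(i)$ be the depth of the strand in position $c$ of column $i$. A wire in that position is given the same depth. By \eqref{eq:cross}, the crossings between columns $i-1$ and $i$ only involve positions of equal depth in column $i-1$. So the depth of a wire grows by $0$ or $1$ at each step. Let $I_r$ be the set of steps $1\le i\le n$ at which the depth of the wire $r$ grows. By (R1), $|I_r|=\eta_r(n)-\eta_r(0)=k$. Let $T(w)$ be the tableau with $k$ rows and $d$ columns whose row $j$ lists the $j$-th smallest elements of $I_1,\dots,I_d$ in weakly increasing order.

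Each wire $r$ also carries a vector, which is $e_r$ in column $0$. At every switch, we add the vector of the lower wire to the vector of the upper wire. Let $v_r(i)$ be the vector of the wire $r$ in column $i$.

\begin{theorem}\label{thm:construction}
A rigid necklace $w$ of rank $d$ has exactly one ruling, and this ruling has $d-1$ switches. The module $M=M(w)$ is given by the lattices
\begin{equation}\label{eq:explicit}
M_i=\bigoplus_{r=1}^dZ\,t^{\,\eta_r(0)+|I_r\cap[1,i]|}\,v_r(i),\qquad 0\le i\le n .
\end{equation}
It has a filtration with the factors $L_{I_1},\dots,L_{I_d}$, where $L_{I_1}$ is a submodule. For $0\le i\le n$ and $0\le j\le k$, the length of $M_0/(t^jM_0+M_i)$ is the number of entries $\le i$ in the first $j$ rows of $T(w)$.
\end{theorem}

\begin{proof}
We first show that the upper triangular group $H$ acts transitively on $X(w)$. Let $\G,\G'\in X(w)$. By the proof of Theorem~\ref{thm:main}, there is an isomorphism $\phi\colon M(\G)\to M(\G')$. Write $\phi=\sum_jt^j\phi_j$ with $\phi_j\in\End(V)$. Each $t^j\phi_j$ is a homomorphism. By Lemma~\ref{lm:graded}(b), one of them is invertible modulo $t$, and hence invertible. The two modules have the same filtration $F_0^\bullet$, so this happens for $j=0$. Thus $\phi_0$ carries the filtrations of $\G$ to those of $\G'$. By Proposition~\ref{prop:gallery-band} it carries $\G$ to $\G'$, and in particular $\phi_0\in H$.

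By the same proposition, the stabiliser of $\G$ is the unit group of the algebra of all $g\in\End(V)$ that preserve every $F_i^j$. This algebra is local, since $M(\G)$ is indecomposable. So the stabiliser is the product of $\CC^*$ and a unipotent group. It is connected and solvable, so the orbit map is Zariski locally trivial. It follows that $[X(w)]$ is $(q-1)^{d-1}$ times a power of $q$. With $z=q^{1/2}-q^{-1/2}$, Lemma~\ref{lm:deodhar} becomes
\[
\sum_{S\ \mathrm{ruling}}z^{|S|}=z^{d-1}q^{b/2}
\]
for some integer $b$. The substitution $q^{1/2}\mapsto-q^{-1/2}$ fixes $z$, so $b=0$. This proves the first statement.

By (R2), we always have $v_r(i)\in e_r+\langle e_1,\dots,e_{r-1}\rangle$, and the same holds between the columns. At each point of the diagram, list the vectors of the wires from top to bottom and take the resulting flag. At a crossing of the positions $c$ and $c+1$, whether it is a switch or not, exactly the $c$-dimensional member changes. By (R1), the last flag is the standard one. So we obtain a gallery of type $w$, and its module is \eqref{eq:explicit}.

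The vectors $v_r(i)$ are unitriangular. Hence intersecting $M$ with the $K$-spans of $e_1,\dots,e_r$ gives the stated filtration. Since $\eta_1(0)\le\dots\le\eta_d(0)$, the vectors $t^{\eta_r(0)}v_r(i)$ also form a basis of $M_0$, for every $i$. Therefore
\[
M_0/M_i\cong\bigoplus_rZ/t^{|I_r\cap[1,i]|}Z,
\]
and the last statement follows.
\end{proof}

It is not necessary to search for the ruling in order to know that it exists. Read the diagram of $w$ as a positive braid. Its closure is a knot. Let $P_w(a,z)$ be the HOMFLYPT polynomial of this knot, normalised by $aP_+-a^{-1}P_-=zP_0$ and by the value $1$ on the unknot. The link between rulings and an extreme coefficient of this polynomial is well known, see \cite{Ru,Ka}.

\begin{prop}\label{prop:test}
A necklace $w$ of rank $d$ is rigid if and only if $\iota(w,w)=d^2-1$ and the coefficient of $a^{1-d-\ell}z^0$ in $P_w$ is non-zero. This can be decided in time polynomial in $n$ and $d$.
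\end{prop}

\begin{proof}
Consider the Hecke algebra of the symmetric group on $d$ letters, with $T_s^2=zT_s+1$. We have $T_vT_s=T_{vs}$ if $vs>v$, and $T_vT_s=T_{vs}+zT_v$ otherwise. So the coefficient of $1$ in the element $T_\beta$ given by the braid is $\sum_Sz^{|S|}$, summed over the rulings.

By \cite{Jones}, $P_w=a^{-\ell}\Tr_d(T_\beta)$. Here $\Tr_1(1)=1$, and for $g,g'$ in the Hecke algebra on $d-1$ letters,
\[
\Tr_d(g)=\frac{a-a^{-1}}{z}\Tr_{d-1}(g),\qquad \Tr_d(gT_{s_{d-1}}g')=a\Tr_{d-1}(gg').
\]
By induction, $\Tr_d$ involves no power of $a$ below $a^{1-d}$, and the coefficient of $a^{1-d}$ in $\Tr_d(T_v)$ is $(-z)^{1-d}$ for $v=1$ and zero otherwise. So the coefficient in the statement is, up to sign, the number of rulings with $d-1$ switches. The first claim now follows from Theorem~\ref{thm:construction}.

Computing $\iota(w,w)$ requires a scan of $nd^2$ pairs, and $\ell\le nd^2$. The coefficient of $z^0$ in the HOMFLYPT polynomial of a knot can be computed in time polynomial in the number of crossings, by Vertigan's algorithm \cite{Prz}.
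\end{proof}

\begin{ex}\label{ex:rank2}
Let $d=2$ and $g=h_0-h_1$, so that $g(i+n)=-g(i)$. In a period of length $n$, the function $g$ has $\iota(w,w)$ local extrema, where constant stretches are ignored, and it has $\ell$ sign changes. Thus $\ell$ is odd and $\ell\le\iota(w,w)$. A ruling exists exactly when $\ell\ge3$. So $w$ is rigid if and only if $g$ consists of three excursions of alternating sign, each with a single extremum. These are the three rectangular boxes of \cite{BBGEL,LY}.

If the heights of the excursions add up to $r$, then the two strands have different letters in $2r$ columns. These columns can be divided cyclically into three excursions in $\frac{2r}{3}\binom{r-1}{2}=2\binom r3$ ways. Hence the number of rigid indecomposable modules of rank $2$ is
\[
\sum_{r\ge3}2\binom r3\binom n{2r}\binom{n-2r}{k-r},
\]
as predicted in \cite{BBGEL,LY}. For $(k,n)=(3,6)$ the rigid necklaces are $(145,236)$ and $(1256,34)$. They are $6$-interlacing, so $\mu=6-4=2$. The necklace $(124,356)$ is also $3$-interlacing with itself, but it has only one crossing and no ruling. So the second condition in the definition of a rigid necklace cannot be dropped.
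\end{ex}

\begin{ex}
Let $(k,n)=(3,8)$ and $w=(147,156,238)$. The non-zero values of $w(p)-w(p+8)$, for $1\le p\le24$, have the signs
\[
+--++--++--++--+\,.
\]
There are four changes from $-$ to $+$. The shift by $16$ gives four more, so $\iota(w,w)=8=3^2-1$. The diagram is as follows, where $s_c$ is a crossing of the positions $c$ and $c+1$ just before the given column.
\[
\begin{array}{c|ccccccccc}
\text{column}&0&1&2&3&4&5&6&7&8\\\hline
\text{order of the strands}&012&201&201&012&102&102&021&201&201\\
\text{crossings}&&s_2s_1&&s_1s_2&s_1&&s_1s_2&s_1&
\end{array}
\]
The third and fifth crossings form a ruling, so $w$ is rigid. The wires give $I_1=138$, $I_2=147$ and $I_3=256$. The vectors $v_1=e_1$ and $v_2=e_2$ do not change. The vector $v_3=e_3$ becomes $e_1+e_3$ in column $3$ and $e_1+e_2+e_3$ in column $4$. The tableau $T(w)$ has the rows $112$, $345$ and $678$.
\end{ex}

\section{Preprojective algebras of type $A$}\label{sec:preproj}

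In this section $m\ge2$ and $(k,n)=(m,2m)$. Let $f\in B$ be the sum of the idempotents $f_l$ at the vertices $l=m+1,\dots,2m$. Every path $x^m$ or $y^m$ passes through one of these vertices. So $\Pi=B/BfB$ is the preprojective algebra of type $A_m$, on the vertices $1,\dots,m$. We lift $\Pi$-modules to $\CM(B)$ in the manner of \cite{JKS,DI}.

If we keep only the arrows $y_i$, a $\Pi$-module becomes a direct sum of interval modules. The multiset of these intervals is the \emph{multisegment} of the module. Multisegments label the irreducible components of the varieties of $\Pi$-modules. A multisegment is called \emph{rigid} if its component has an open orbit, or equivalently if it is the multisegment of a rigid module \cite{LM}.

The indecomposable summands of $Bf$ are the rank $1$ modules $Bf_l=L_{\{l+1,\dots,l+m\}}$, for $m<l\le2m$, with indices taken modulo $2m$. We call a necklace \emph{admissible} if it is none of these $m$ subsets and each of its strands satisfies
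\begin{equation}\label{eq:monotone}
w_a(m+2)\le w_a(m+3)\le\dots\le w_a(2m).
\end{equation}
For $M\in\CM(B)$, put $P(M)=BfM$ and $\pi M=M/P(M)$. Then $\pi M$ is a finite-dimensional $\Pi$-module.

\begin{theorem}\label{thm:preproj}
The map $w\mapsto\pi M(w)$ is a bijection from the admissible rigid necklaces to the isomorphism classes of rigid indecomposable $\Pi$-modules. For $w\ne w'$ of ranks $d$ and $d'$,
\[
\Ext^1_\Pi(\pi M(w),\pi M(w'))=0\iff\iota(w,w')=dd' .
\]
The multisegment of $\pi M(w)$ has one segment $[j,i-1]$ for each entry $i$ in row $j$ of $T(w)$ with $j<i\le m+1$.
\end{theorem}

\begin{proof}
Let $\mathcal E\subset\CM(B)$ be the full subcategory of modules $M$ for which $P(M)$ is projective. It is closed under direct summands, and for $M\in\mathcal E$ the module $P(M)$ is a direct sum of modules $Bf_l$ with $m<l\le 2m$.

We first show that every finite-dimensional $\Pi$-module $Y$ has the form $\pi M$ with $M\in\mathcal E$. By \cite[Lemma 3.6]{JKS}, $Bf_l\cong\Hom_Z(f_{l+m}B,Z)$. Therefore $(Bf_l\otimes_ZK)/Bf_l$ is the injective hull of the simple module at the vertex $l+m$. The socle of $Y$ is supported on $1,\dots,m$. So $Y$ embeds in $(P\otimes_ZK)/P$ for a direct sum $P$ of modules $Bf_l$ with $m<l\le2m$. The preimage $M$ of $Y$ in $P\otimes_ZK$ lies in $\CM(B)$. Since $fY=0$, we have $P(M)=P$ and $\pi M=Y$.

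Next let $M,M'\in\mathcal E$. By \cite[Corollary 3.7]{JKS}, $\Ext^j_B(M,P(M'))=0$ for $j>0$. Also $\Hom(P(M),\pi M')=0$ and $\Ext^1_B(P(M),\pi M')=0$. The long exact sequences show that
\[
\Hom(M,M')\to\Hom(M,\pi M')=\Hom(\pi M,\pi M')
\]
is surjective, and that
\[
\Ext^1_B(M,M')\cong\Ext^1_B(M,\pi M')\cong\Ext^1_B(\pi M,\pi M')=\Ext^1_\Pi(\pi M,\pi M').
\]
The last equality holds because the modules killed by $f$ are closed under extensions. Thus $\pi$ is full and dense on $\mathcal E$, and it preserves $\Ext^1$. Indecomposable objects of $\mathcal E$ have local endomorphism rings. So $\pi$ gives a bijection from those which are not summands of $Bf$ to the indecomposable $\Pi$-modules.

We now decide when $M=M(w)$ lies in $\mathcal E$. The module $P=P(M)$ has rank $d$, so it is projective if and only if its top has dimension $d$. Its lattices are $P_l=M_l$ for $m<l\le2m$, and
\begin{equation}\label{eq:P}
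P_i=t^iM_0+M_{m+1}\qquad\text{for }1\le i\le m .
\end{equation}
The top at the vertex $l$ is $P_l/(tP_{l-1}+P_{l+1})$. It is zero for $1\le l\le m$. By \eqref{eq:chain} and \eqref{eq:P}, we have $tP_m\subset M_{m+2}$ and $P_1\subset tM_{-1}$. So the remaining vertices contribute as follows.
\begin{itemize}
\item At $m+1$ the top is $M_{m+1}/M_{m+2}$. Its dimension is the number of strands with $w_a(m+2)=1$.
\item At $2m$ the top is $M_{2m}/tM_{2m-1}$. Its dimension is the number of strands with $w_a(2m)=0$.
\item For $m+1<l<2m$ it is the top of $\ov M$ at $l$. Its dimension is the number of strands with $w_a(l)=0$ and $w_a(l+1)=1$.
\end{itemize}
Hence the strand $a$ contributes the number of occurrences of $01$ in the sequence $0,w_a(m+2),\dots,w_a(2m),1$. This number is at least $1$, with equality exactly when \eqref{eq:monotone} holds. The first two statements now follow from Theorems~\ref{thm:main} and~\ref{thm:ext}.

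Finally, let $1\le j\le i\le m$. By \eqref{eq:P}, the map $y^{i-j}\colon(\pi M)_i\to(\pi M)_j$ has rank
\[
\len M_0/(t^jM_0+M_{m+1})-\len M_0/(t^jM_0+M_i).
\]
By Theorem~\ref{thm:construction}, this is the number of entries in the first $j$ rows of $T(w)$ that lie in $[i+1,m+1]$. That is the number of the stated segments which contain $[j,i]$. These ranks determine the multisegment.
\end{proof}

\begin{corollary}
A multisegment supported on $[1,m]$ is rigid if and only if it is a sum, with repetitions allowed, of the multisegments of admissible rigid necklaces $w_1,\dots,w_s$, of ranks $d_1,\dots,d_s$, such that $\iota(w_a,w_b)=d_ad_b$ for $a\ne b$. \qed
\end{corollary}

\begin{ex}
For $m=2,3,4$ there are $4$, $11$ and $26$ admissible necklaces of rank $1$. By Example~\ref{ex:rank2}, there are $0$, $1$ and $14$ admissible rigid necklaces of rank $2$. The sums $4$, $12$ and $40$ are the known numbers of indecomposable modules in these three representation-finite cases \cite{GLS05}.
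\end{ex}

Two questions are left open. We pass from a necklace to its tableau and its multisegment, but we have no direct rule in the opposite direction. We also do not describe mutation in terms of necklaces. By Theorems~\ref{thm:main} and~\ref{thm:ext}, the maximal rigid modules correspond to the maximal families of rigid necklaces that are pairwise $dd'$-interlacing. So the reachability conjecture for $\CM(B_{k,n})$ is equivalent to a purely combinatorial statement: any two such families are connected by exchanging one necklace at a time.

\begin{thebibliography}{99}\small

\bibitem{BB} K. Baur and D. Bogdanic. Extensions between Cohen-Macaulay modules of Grassmannian cluster categories. \emph{J. Algebraic Combin.} 45 (2017).

\bibitem{BBGE} K. Baur, D. Bogdanic, and A. Garcia Elsener. Cluster categories from Grassmannians and root combinatorics. \emph{Nagoya Math. J.} 240 (2020).

\bibitem{BBGEL} K. Baur, D. Bogdanic, A. Garcia Elsener, and J.-R. Li. Rigid indecomposable modules in Grassmannian cluster categories. arXiv:2011.09227.

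\bibitem{BBL} K. Baur, D. Bogdanic, and J.-R. Li. Construction of rank 2 indecomposable modules in Grassmannian cluster categories. arXiv:2011.14176.

\bibitem{BFL} K. Baur, C. Fu, and J.-R. Li. A correspondence between additive and monoidal categorifications with application to Grassmannian cluster categories. arXiv:2410.04401.

\bibitem{BR} M. C. R. Butler and C. M. Ringel. Auslander-Reiten sequences with few middle terms and applications to string algebras. \emph{Comm. Algebra} 15 (1987).

\bibitem{CP} Yu. V. Chekanov and P. E. Pushkar. Combinatorics of fronts of Legendrian links and the Arnol'd 4-conjectures. \emph{Russian Math. Surveys} 60 (2005).

\bibitem{DI} L. Demonet and O. Iyama. Lifting preprojective algebras to orders and categorifying partial flag varieties. \emph{Algebra Number Theory} 10 (2016).

\bibitem{Deo} V. V. Deodhar. On some geometric aspects of Bruhat orderings. I. \emph{Invent. Math.} 79 (1985).

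\bibitem{FZ} S. Fomin and A. Zelevinsky. Cluster algebras. II. Finite type classification. \emph{Invent. Math.} 154 (2003).

\bibitem{FG} C. Fu and Y. Gyoda. Compatibility degree of cluster complexes. \emph{Ann. Inst. Fourier} 74 (2024).

\bibitem{FK} C. Fu and B. Keller. On cluster algebras with coefficients and 2-Calabi-Yau categories. \emph{Trans. Amer. Math. Soc.} 362 (2010).

\bibitem{GLS05} C. Geiss, B. Leclerc, and J. Schr\"oer. Semicanonical bases and preprojective algebras. \emph{Ann. Sci. \'Ecole Norm. Sup.} 38 (2005).

\bibitem{GLS08} C. Geiss, B. Leclerc, and J. Schr\"oer. Partial flag varieties and preprojective algebras. \emph{Ann. Inst. Fourier} 58 (2008).

\bibitem{GP} I. M. Gelfand and V. A. Ponomarev. Indecomposable representations of the Lorentz group. \emph{Russian Math. Surveys} 23 (1968).

\bibitem{JKS} B. T. Jensen, A. D. King, and X. Su. A categorification of Grassmannian cluster algebras. \emph{Proc. Lond. Math. Soc.} 113 (2016).

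\bibitem{Jones} V. F. R. Jones. Hecke algebra representations of braid groups and link polynomials. \emph{Ann. of Math.} 126 (1987).

\bibitem{Ka} T. K\'alm\'an. Meridian twisting of closed braids and the Homfly polynomial. \emph{Math. Proc. Cambridge Philos. Soc.} 146 (2009).

\bibitem{Kr} H. Krause. Maps between tree and band modules. \emph{J. Algebra} 137 (1991).

\bibitem{KO} S. A. Kuleshov and D. O. Orlov. Exceptional sheaves on del Pezzo surfaces. \emph{Russian Acad. Sci. Izv. Math.} 44 (1995).

\bibitem{Lap} E. Lapid. A greedy open-orbit criterion for solvable algebraic group actions, with applications to Lusztig's nilpotent varieties. arXiv:2608.14413.

\bibitem{LM} E. Lapid and A. M\'inguez. Geometric conditions for $\square$-irreducibility of certain representations of the general linear group over a non-archimedean local field. \emph{Adv. Math.} 339 (2018).

\bibitem{LY} I. Le and E. Y{\i}ld{\i}r{\i}m. Cluster categorification of rank 2 webs. arXiv:2402.14501.

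\bibitem{LZ} B. Leclerc and A. Zelevinsky. Quasicommuting families of quantum Pl\"ucker coordinates. \emph{Amer. Math. Soc. Transl. Ser. 2} 181 (1998).

\bibitem{Oort} F. Oort. A stratification of a moduli space of abelian varieties. In \emph{Moduli of abelian varieties}, Progr. Math. 195, Birkh\"auser, 2001.

\bibitem{Prz} J. H. Przytycki. The first coefficient of Homflypt and Kauffman polynomials: Vertigan proof of polynomial complexity using dynamic programming. arXiv:1707.07733.

\bibitem{Ru} D. Rutherford. The Thurston-Bennequin number, Kauffman polynomial, and ruling invariants of a Legendrian link: the Fuchs conjecture and beyond. \emph{Int. Math. Res. Not.} (2006).

\bibitem{Scott} J. S. Scott. Grassmannians and cluster algebras. \emph{Proc. London Math. Soc.} 92 (2006).

\end{thebibliography}

\end{document}
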